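\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\jp}[1]{\langle #1\rangle}

\title{Backscattering Determines the Convex Hull of a Scatterer, and Almost Every Potential}
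\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the backscattering amplitude of a compactly supported potential determines the convex hull of its support. In particular, only the zero potential has zero backscattering. The potential may be large and complex, and in dimensions two and three it need only be bounded. The same conclusion holds for smooth sound speeds and dielectrics. We then prove global uniqueness outside a set of infinite codimension. Almost every smooth potential supported in a convex body is determined by its backscattering among all smooth compactly supported potentials. It is also determined by the scattering from a single incident direction, among all smooth potentials supported in that body.
\end{abstract}

\section{Introduction}

An antenna that transmits and receives from the same place records one echo for each direction and each frequency. In $\R^n$ these data depend on $n$ variables, exactly as many as the medium that produced them. The inverse backscattering problem asks whether they determine that medium. The fixed angle problem asks the same for one incident direction and all directions of observation. In the Born approximation both sets of data are the Fourier transform of the unknown. The difficulty is that, for a strong scatterer, multiple scattering might cancel single scattering.

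Let $n\ge2$, and let $R(k)$ be convolution with the outgoing fundamental solution $\Phi_k$ of $-\Delta-k^2$. Thus $R(k)=(-\Delta-k^2)^{-1}$ for $\im k>0$, and for real $k\ne0$ it is the boundary value. Our starting point is the translation-invariant estimate of Bl{\aa}sten and Sylvester \cite{BS}: for real $k\neq0$ and $f$ supported in $D_s$,
\begin{equation}\label{BS}
\norm{R(k)f}_{L^2(D_r)}\le C\,\frac{\sqrt{d_rd_s}}{|k|}\,\norm{f}_{L^2(D_s)}.
\end{equation}
We use it only for balls and cubes, with $d_r$ and $d_s$ their ordinary diameters. On a fixed ball the bound $C/|k|$ goes back to Agmon \cite{Agmon}, and holds for all $k$ with $\im k\ge0$ and $|k|\ge1$.

Let $q$ be bounded and compactly supported, and possibly complex. For large $|k|$ and unit vectors $\theta,\omega$, the estimate lets us define the total wave and the scattering amplitude by
\begin{equation}\label{LS}
u=e^{ik\theta\cdot x}-R(k)(qu),\qquad
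A_q(k,\theta,\omega)=\int e^{-ik\omega\cdot x}\,q\,u\,dx.
\end{equation}
The \emph{backscattering data} are the values $A_q(k,\theta,-\theta)$. The \emph{fixed angle data} are the values $A_q(k,e,\omega)$, for one fixed unit vector $e$. Two potentials have the same data if these values agree for all large $k>0$ and all $\theta$, respectively all $\omega$. By analyticity, agreement on any nonempty open set of frequencies and directions is enough.

The next statement collects Theorems \ref{th:hull} and \ref{th:generic}. A convex body is a compact convex set with nonempty interior.

\begin{theorem*}
Let $n\ge2$.
\begin{enumerate}
\item Within the class $C^n_c(\R^n)$, and within $L^\infty_c(\R^n)$ if $n\le3$, the backscattering data of $q$ determine the convex hull of $\supp q$. If they vanish, then $q=0$.
\item Let $D$ be a convex body, and $\cD$ the space of real (or of complex) smooth functions supported in $D$. There is a set $\cN\subset\cD$ of infinite codimension such that, for every $q\in\cD\setminus\cN$ and \emph{every} $p\in C^{n+1}_c(\R^n)$:
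\begin{enumerate}
\item if $p$ and $q$ have the same backscattering data, then $p=q$;
\item if $p$ and $q$ have the same fixed angle data and $\supp p\subset D$, then $p=q$.
\end{enumerate}
The set $\cN$ is meagre, and is null for every Gaussian measure on $\cD$ with full support.
\end{enumerate}
\end{theorem*}

Earlier uniqueness theorems restrict both of the potentials being compared. Eskin and Ralston \cite{ER} showed that the backscattering map is locally invertible on an open dense set; see also Melrose and Uhlmann \cite{MU}. Stefanov \cite{St92} proved, for both problems, local uniqueness near generic potentials and uniqueness for generic pairs. These results leave room for a distant second potential with the same data, even when the first potential is zero. Backscattering uniqueness is also known when $p\ge q$ \cite{St90}, and when $p-q$ is angularly controlled \cite{RU}. Rakesh and Salo \cite{RS1,RS2} proved uniqueness from two opposite incident directions, and from one direction under symmetry or control hypotheses.

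Part 2 allows a competitor of any size. To our knowledge, even the question of whether zero backscattering forces $q=0$ has remained open; see the discussion in \cite{RU}. Part 1 answers it. Haddar, Kusiak and Sylvester \cite{HKS} showed that backscattering at one frequency determines a convex set that lies inside the convex hull of the scatterer. Part 1 says that a band of frequencies determines the hull itself. In Section \ref{sec:ex} we prove this also for acoustic and electromagnetic media, with no condition on their rays.

For part 1 we continue the data to complex incident directions. Exponentially growing waves are a standard tool \cite{SU}, but here we keep the physical outgoing resolvent. In backscattering, the transmitted and the received wave grow toward the same edge of the support, and we show that single scattering dominates there. For part 2 we use the Fredholm structure found in \cite{ER,St92}, and a dimension count of the kind used in embedding theorems \cite{SYC}. The new step is Proposition \ref{prop:rank}. It shows that the linearizations of the data at any two different potentials have ranges that differ in infinitely many directions.

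\section{The case of zero backscattering}\label{sec:zero}

We first show how the method works when $q\in C^n_c$ has zero backscattering. Throughout, $\hat q(\xi)=\int e^{-ix\cdot\xi}q\,dx$, and the dot product on $\C^n$ is bilinear. Constants may depend on the potentials, but not on the parameters $k$, $\xi$, $\tau$ and $\lambda$.

For the moment let $q$ be any bounded potential, supported in a ball $D$. There is a $k_0$, depending only on $D$ and a bound for $\norm q_\infty$, such that $R(k)q$ has norm at most $1/2$ on $L^2(D)$ when $\im k\ge0$ and $|k|\ge k_0$. For such $k$ and any $\zeta\in\C^n$, define
\[
u=e^{i\zeta\cdot x}-R(k)(qu),\qquad F(k,\zeta)=\int e^{i\zeta\cdot x}\,q\,u\,dx.
\]
If $z=\zeta\cdot\zeta$ is not real and $|z|>k_0^2$, we set $a_q(\zeta)=F(k,\zeta)$, where $k^2=z$ and $\im k>0$.

\begin{lemma}\label{lem:cont}
The backscattering data determine $a_q(\zeta)$. Either set of data determines its own values for all real $k$ with $|k|>k_0$, including negative $k$.
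\end{lemma}

\begin{proof}
For real $\theta$ and $\omega$, the function $A_q(k,\theta,\omega)$ is holomorphic in $\{\im k>0,\ |k|>k_0\}$ and continuous up to the real axis. It is therefore determined by its values on a real interval. This proves the second claim, and shows that the backscattering data determine $F(k,k\theta)$ for complex $k$ and real unit $\theta$.

For fixed $k$, the function $F(k,k\theta)$ is holomorphic on the quadric $\{\theta\in\C^n:\theta\cdot\theta=1\}$. This is a connected complexification of the real sphere, so the function is determined on all of it. Take $\theta=\zeta/k$.
\end{proof}

Fix a unit vector $\nu$. For large $\tau>0$ write
\begin{equation}\label{notation}
q_\tau=e^{\tau\nu\cdot x}q,\qquad \zeta=\xi-i\tau\nu,\qquad
\Gamma_\tau=\{\xi\in\R^n:|\nu\cdot\xi|\ge\tau^{-1/2}\}.
\end{equation}
Then $z=|\xi|^2-\tau^2-2i\tau\,\nu\cdot\xi$, so $|\im z|\ge2\tau^{1/2}$ on $\Gamma_\tau$, and $a_q(\zeta)$ is defined there. The function $v=R(k)(qu)$ belongs to $H^2(\R^n)$, and
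\begin{equation}\label{split}
(-\Delta+q-z)v=e^{i\xi\cdot x}q_\tau,\qquad
a_q(\zeta)=\widehat{q_{2\tau}}(-2\xi)-\int e^{i\xi\cdot x}q_\tau\,v\,dx.
\end{equation}
Multiplying the equation by $\bar v$, integrating, and taking imaginary parts gives $(|\im z|-\norm q_\infty)\norm v_2\le\norm{q_\tau}_2$. Hence, for large $\tau$,
\begin{equation}\label{born}
\big|a_q(\xi-i\tau\nu)-\widehat{q_{2\tau}}(-2\xi)\big|\le\tau^{-1/2}\norm{q_\tau}_2^2,
\qquad \xi\in\Gamma_\tau.
\end{equation}
The Born term and the error carry the same total weight $e^{2\tau\nu\cdot x}$. They can be compared by means of the following inequality.

\begin{lemma}\label{lem:edge}
Let $N\ge0$ be an integer and $q\in C_c^{n+N}(\R^n)$. For all large $\tau$,
\begin{equation}\label{edge}
\norm{q_\tau}_\infty^2\le C\,S_N(\tau),\qquad\text{where}\quad
S_N(\tau)=\sup_{\xi\in\Gamma_\tau}\frac{|\widehat{q_{2\tau}}(-2\xi)|}{(\tau+|\xi|)^N}.
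\end{equation}
\end{lemma}

Suppose now that $q\in C^n_c$ has zero backscattering. Then $a_q=0$ by Lemma \ref{lem:cont}, and \eqref{born} and \eqref{edge} give
\[
\norm{q_\tau}_\infty^2\le C\,S_0(\tau)\le C\tau^{-1/2}\norm{q_\tau}_\infty^2 .
\]
For large $\tau$ this forces $q=0$. It remains to prove Lemma \ref{lem:edge}.

\section{Exponentially weighted norms}

The weight concentrates $q_\tau$ near the edge of the support, where $q$ is small. We recover the value of $q$ at one point there by smoothing at a suitable scale.

\begin{proof}[Proof of Lemma \ref{lem:edge}]
Assume $q\ne0$ and put $m=n+N$. Let $S$ be the supremum in \eqref{edge}, taken over all of $\R^n$.

We first compare $S$ with $S_N(\tau)$. We have $q_{2\tau}=\beta q_{2\tau}$ for a fixed $\beta\in C_c^\infty$, so $\nabla\widehat{q_{2\tau}}=(2\pi)^{-n}\nabla\hat\beta*\widehat{q_{2\tau}}$. Also $\tau+|\xi'|\le(\tau+|\xi|)(1+|\xi-\xi'|)$ for $\tau\ge1$. It follows that the quotient in \eqref{edge} is a Lipschitz function of $\xi$ with constant $CS$. Every point of $\R^n$ is within $\tau^{-1/2}$ of $\Gamma_\tau$, so $S\le2S_N(\tau)$ for large $\tau$.

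Let $x_0$ be a point where $|q_\tau|$ is largest, and let $\epsilon=|q(x_0)|>0$. Then $|q(x_0+t\nu)|\le\epsilon e^{-\tau t}$ for all $t$. Choose $c>0$ with $(1+e^{-c})^m\le3/2$. The $m$-th difference of $q$ with step $c\nu/\tau$ satisfies
\[
\frac\epsilon2\le\Big|\sum_{j=0}^m(-1)^j\binom mj q\Big(x_0+\frac{jc}{\tau}\nu\Big)\Big|\le C\tau^{-m}.
\]

Take $\phi\in C_c^\infty$ with integral one and vanishing moments of orders $1,\dots,m-1$, and let $\phi_r=r^{-n}\phi(\cdot/r)$. By Taylor's formula, $|q*\phi_r-q|\le C_1r^m$. Define $r$ by $C_1r^m=\epsilon/2$. Then
\[
|q*\phi_r(x_0)|\ge\epsilon/2\qquad\text{and}\qquad r\tau\le C.
\]
Because $r\tau$ is bounded, $\psi=e^{2\tau\nu\cdot x}\phi_r$ satisfies $|\hat\psi(\xi)|\le C(1+r|\xi|)^{-m-1}$, and $\tau+|\xi|\le Cr^{-1}(1+r|\xi|)$. Since $q_{2\tau}*\psi=e^{2\tau\nu\cdot x}(q*\phi_r)$, Fourier inversion gives
\[
\frac\epsilon2\,e^{2\tau\nu\cdot x_0}
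\le CS\int\frac{(\tau+|\xi|)^N}{(1+r|\xi|)^{m+1}}\,d\xi
\le CSr^{-m}\le \frac{CS}{\epsilon}.
\]
This is \eqref{edge}, because $\epsilon^2e^{2\tau\nu\cdot x_0}=\norm{q_\tau}_\infty^2$.
\end{proof}

For $q\ne0$ let $H_q(\nu)=\max\{\nu\cdot x:x\in\supp q\}$. This function determines the convex hull of $\supp q$. For every bounded, compactly supported $q\neq0$,
\begin{equation}\label{type}
\lim_{\tau\to\infty}\tau^{-1}\log\norm{q_\tau}_2=\lim_{\tau\to\infty}\tau^{-1}\log\norm{q_\tau}_\infty=H_q(\nu).
\end{equation}

\begin{proposition}\label{prop:abstract}
Let $0\ne q\in C_c^{n+N}(\R^n)$. Suppose that a function $a$ satisfies
\[
\big|a(\xi-i\tau\nu)-\widehat{q_{2\tau}}(-2\xi)\big|\le C\tau^{-1/2}(\tau+|\xi|)^N\norm{q_\tau}_2^2
\]
for large $\tau$ and $\xi\in\Gamma_\tau$. Then
\[
H_q(\nu)=\lim_{\tau\to\infty}\frac1{2\tau}\log\,\sup_{\xi\in\Gamma_\tau}\frac{|a(\xi-i\tau\nu)|}{(\tau+|\xi|)^N}.
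\]
\end{proposition}

\begin{proof}
By Lemma \ref{lem:edge}, the supremum equals $(1+O(\tau^{-1/2}))S_N(\tau)$, and
$c\norm{q_\tau}_\infty^2\le S_N(\tau)\le Ce^{2\tau H_q(\nu)}$. Now use \eqref{type}.
\end{proof}

\section{Estimates for the Born series}\label{sec:born}

This section prepares the proof of part 2. Fix a convex body $D$, and a function $\beta\in C_c^\infty$ equal to one on $D-D$. Between points of $D$ we may replace the kernel $\Phi_k$ by $\beta\Phi_k$. Let $m_k=\widehat{\beta\Phi_k}$.

\begin{lemma}\label{lem:mult}
For real $k\ne0$ we have $\norm{m_k}_\infty\le C/|k|$.
\end{lemma}

\begin{proof}
We must bound convolution with $\beta\Phi_k$ on $L^2(\R^n)$. Write
$\beta(x-y)=(2\pi)^{-n}\int\hat\beta(\rho)e^{i\rho\cdot x}e^{-i\rho\cdot y}d\rho$.
By \eqref{BS}, the operator has norm at most $C/|k|$ between any two cubes of the unit lattice. Each cube interacts with a bounded number of others.
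\end{proof}

We also need the leading term of geometric optics. Put
\[
If(x,\omega)=\int_0^\infty f(x+t\omega)\,dt.
\]

\begin{lemma}\label{lem:optics}
Let $f\in C_c^\infty$ and $|\theta|=1$. As $k\to\pm\infty$, locally uniformly in $x$,
\[
k\,e^{-ik\theta\cdot x}R(k)(e^{ik\theta\cdot x}f)\longrightarrow\frac i2\,If(x,-\theta).
\]
\end{lemma}

\begin{proof}
For either sign of $k$, the left side equals
\[
\frac1{2(2\pi)^n}\int\frac{e^{ix\cdot\rho}\hat f(\rho)}{\theta\cdot\rho+|\rho|^2/(2k)-i0}\,d\rho .
\]
Insert a smooth cutoff $\gamma(\rho/k)$, supported in $|\rho|<|k|/2$ and equal to one for $|\rho|\le|k|/4$. The discarded part of the numerator is $O(|k|^{-\infty})$ in the Schwartz space. It is paired with $1/k$ times a dilate of a fixed tempered distribution, so its contribution tends to zero.

In the remaining part, replace the coordinate $\theta\cdot\rho$ by $\theta\cdot\rho+|\rho|^2/(2k)$. This change of variables has Jacobian between $1/2$ and $3/2$, has bounded derivatives, and tends locally to the identity. The new numerator therefore tends to $e^{ix\cdot\rho}\hat f(\rho)$ in the Schwartz space. Finally, $(\theta\cdot\rho-i0)^{-1}=i\int_0^\infty e^{-it\theta\cdot\rho}dt$.
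\end{proof}

We parametrize both sets of data by $\xi=k(\omega-\theta)$. For $e\cdot\xi\ne0$ let
\begin{align}
k&=\frac{|\xi|}2,& \omega&=\frac{\xi}{|\xi|},& \theta&=-\omega &&\text{(backscattering)},\label{parB}\\
k&=-\frac{|\xi|^2}{2\,e\cdot\xi},& \omega&=e-\frac{2(e\cdot\xi)}{|\xi|^2}\,\xi,& \theta&=e &&\text{(fixed angle)}.\label{parF}
\end{align}
In both cases $|k|\ge|\xi|/2$, and we write $\cA(q)(\xi)=A_q(k,\theta,\omega)$.

\begin{definition}
For $s>n$, let $X^s$ be the Banach space of complex functions $q$ supported in $D$ with
\[
\norm q_{X^s}=\sup_\xi\jp\xi^s|\hat q(\xi)|<\infty,\qquad \jp\xi=(1+|\xi|^2)^{1/2}.
\]
Given $\Lambda$, let $Y^s$ be the Banach space of functions $y$ on $U=\{|\xi|>\Lambda,\ e\cdot\xi\ne0\}$ with $\norm y_{Y^s}=\sup_U\jp\xi^s|y|<\infty$.
\end{definition}

The Born series is $\cA(q)=\hat q+\cB(q)$, where $\cB(q)=\sum_{j\ge2}(-1)^{j-1}T_j(q,\dots,q)$ and
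\[
T_j(q_1,\dots,q_j)(\xi)=\int e^{-ik\omega\cdot x}\,q_1R(k)q_2\cdots R(k)q_j\,e^{ik\theta\cdot x}\,dx.
\]
The next two statements are a version of the Fredholm property in \cite{ER,St92}.

\begin{proposition}\label{prop:born}
Let $s>n$ and $M>0$. If $\Lambda$ is large enough, $\cB$ is a bounded holomorphic map from $\{\norm q_{X^s}<2M\}$ into $Y^{s+1}$. For $\norm q_{X^s}\le M$ and $h\in X^s$, its derivative satisfies, on $U$,
\begin{gather}
|d\cB_qh|\le C\norm{\hat h}_\infty,\label{weak}\\
|d\cB_qh+T_2(q,h)+T_2(h,q)|\le C\jp\xi^{-s-2}\norm h_{X^s}.\label{second}
\end{gather}
\end{proposition}

\begin{proof}
On the Fourier side,
\[
T_j=(2\pi)^{-n(j-1)}\int_{\rho_1+\dots+\rho_j=\xi}\ \prod_{l=1}^j\hat q_l(\rho_l)\prod_{l=2}^jm_k(k\theta+\rho_l+\dots+\rho_j)\,d\rho_2\cdots d\rho_j .
\]
Lemma \ref{lem:mult} gives
\begin{equation}\label{conv}
|T_j|\le(C/|\xi|)^{j-1}\,|\hat q_1|*\dots*|\hat q_j|(\xi).
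\end{equation}
At least one $\rho_l$ has $\jp{\rho_l}\ge\jp\xi/j$, and $\norm{\hat q}_1\le C\norm q_{X^s}$. Hence
\[
|T_j|\le j^{s+1}\jp\xi^{-s}(C/|\xi|)^{j-1}\prod_l\norm{q_l}_{X^s}.
\]
Summing over $j\ge2$ proves the first claim. Differentiating term by term and summing over $j\ge3$ proves \eqref{second}. For \eqref{weak}, apply Young's inequality to \eqref{conv}.
\end{proof}

We also take $\Lambda>2k_0$, so that, by Lemma \ref{lem:cont}, potentials in this ball have the same data exactly when $\cA(p)=\cA(q)$ on $U$. By Cauchy's estimates, $\cB$ and $d\cB$ are Lipschitz on the ball of radius $M$. We write
\[
L_qh=d\cA_qh=\hat h+d\cB_qh,\qquad L_q:X^s\to Y^s.
\]

\begin{corollary}\label{cor:fred}
There is a bounded linear map $\pi:X^s\to\C^\kappa$, with $\kappa<\infty$, such that for all $p,p'$ of norm at most $M$ and all $h\in X^s$,
\begin{align}
\norm{p-p'}_{X^s}&\le C\norm{\cA(p)-\cA(p')}_{Y^s}+C|\pi(p-p')|,\label{proper}\\
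\norm h_{X^s}&\le C\norm{L_ph}_{Y^s}+C|\pi h|.\label{lin}
\end{align}
In particular, $L_p$ has closed range.
\end{corollary}

\begin{proof}
For \eqref{proper} put $h=p-p'$ and $y=\cA(p)-\cA(p')$. For \eqref{lin} put $y=L_ph$. In both cases $|\hat h-y|\le C\jp\xi^{-s-1}\norm h_{X^s}$ on $U$. Since $\hat h$ is continuous, outside a large ball we get
\[
\jp\xi^s|\hat h(\xi)|\le\norm y_{Y^s}+\tfrac12\norm h_{X^s}.
\]
Let $\pi h$ list the values of $\hat h$ on a fine finite net in that ball. Since $|\nabla\hat h|\le C\norm h_{X^s}$, inside the ball we have $\jp\xi^s|\hat h|\le C|\pi h|+\frac12\norm h_{X^s}$. This proves both estimates. By \eqref{lin}, $L_p$ is bounded below on $\ker\pi$, which has finite codimension, so its range is closed.
\end{proof}

\begin{corollary}\label{cor:smooth}
If $p\in X^{n+1}$ has the same data as a smooth $q$ supported in $D$, then $p$ is smooth.
\end{corollary}

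\begin{proof}
By Proposition \ref{prop:born}, $\cA(q)$ decreases faster than any power of $|\xi|$. If $p\in X^s$, then $\hat p=\cA(q)-\cB(p)=O(|\xi|^{-s-1})$ for large $\xi$. So $p\in X^{s+1}$, and we iterate.
\end{proof}

\section{The convex hull of the support}

\begin{theorem}\label{th:hull}
Let $q\ne0$ be a complex potential, and use the notation \eqref{notation}. If $q\in C^n_c(\R^n)$, then
\begin{equation}\label{form1}
H_q(\nu)=\lim_{\tau\to\infty}\frac1{2\tau}\log\norm{a_q(\cdot-i\tau\nu)}_{L^\infty(\Gamma_\tau)}.
\end{equation}
If $n\le3$ and $q\in L^\infty_c(\R^n)$, then
\begin{equation}\label{form2}
H_q(\nu)=\lim_{\tau\to\infty}\frac1{2\tau}\log\norm{a_q(\cdot-i\tau\nu)}_{L^2(\Gamma_\tau)}.
\end{equation}
In either class, the backscattering data of $q$ are not identically zero, and they determine the convex hull of $\supp q$.
\end{theorem}

For a bounded potential Lemma \ref{lem:edge} is not available. We use Plancherel's formula instead, which calls for an $L^2$ form of \eqref{born}. For real $\zeta$, bounds on double scattering of the kind below appear in \cite{BM,RV}.

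\begin{lemma}\label{lem:L2}
If $n\le3$ and $q\in L^\infty_c(\R^n)$, then for large $\tau$
\[
\Big(\int_{\Gamma_\tau}\big|a_q(\xi-i\tau\nu)-\widehat{q_{2\tau}}(-2\xi)\big|^2d\xi\Big)^{1/2}\le C\norm{q_\tau}_2^2 .
\]
\end{lemma}

\begin{proof}
Let $g=e^{i\xi\cdot x}q_\tau$. The function $v$ in \eqref{split} satisfies $v=R(k)g-R(k)(qv)$, so
\[
\int gv=\int g\,R(k)g-\int\big(R(k)g\big)\,q\,v=:B_2-B_3.
\]
On a ball containing $\supp q$, both $R(k)g$ and $v$ have $L^2$ norm at most $C|k|^{-1}\norm{q_\tau}_2$. Thus $|B_3|\le C|z|^{-1}\norm{q_\tau}_2^2$. Rescaling $\xi$ by $\tau$,
\[
\int_{\Gamma_\tau}\frac{d\xi}{|z|^2}
=\tau^{n-4}\int_{|\nu\cdot\xi|\ge\tau^{-3/2}}\frac{d\xi}{(|\xi|^2-1)^2+4(\nu\cdot\xi)^2}
\le C\tau^{n-4}\log\tau .
\]
Indeed, the integrand is integrable at infinity because $n\le3$, and it blows up like the inverse square of the distance to a submanifold of codimension two. This takes care of $B_3$.

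For the other term, write $B_2=\int\Phi_k(w)W(\xi,w)\,dw$, where
\[
W(\xi,w)=\int e^{2i\xi\cdot x}q_\tau(x+w/2)\,q_\tau(x-w/2)\,dx.
\]
This vanishes unless $w$ lies in a fixed ball. For $n=2,3$, $\im k\ge0$ and $|k|\ge1$, we have $|\Phi_k(w)|\le C|w|^{-(n-1)/2}$, which is locally square integrable. By the Cauchy--Schwarz inequality and Plancherel's formula,
\[
\int_{\Gamma_\tau}|B_2|^2d\xi\le C\iint|W|^2\,dw\,d\xi\le C\norm{q_\tau}_2^4.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:hull}]
Formula \eqref{form1} follows from \eqref{born} and Proposition \ref{prop:abstract} with $N=0$.

For \eqref{form2}, write $H=H_q(\nu)$ and fix $\delta>0$. Splitting the support at $\nu\cdot x=H-\delta$ gives
\[
\norm{q_\tau}_2^2\le\norm q_\infty\norm{q_{2\tau}}_1\le C\delta^{1/2}\norm{q_{2\tau}}_2+Ce^{2\tau(H-\delta)}.
\]
By \eqref{type}, the last term is $o(\norm{q_{2\tau}}_2)$. Since $\delta$ is arbitrary, $\norm{q_\tau}_2^2=o(\norm{q_{2\tau}}_2)$.

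Next apply the Cauchy--Schwarz inequality in the variable $\nu\cdot x$, and Plancherel's formula in the others. This gives
\[
\int_{\R^n\setminus\Gamma_\tau}|\widehat{q_{2\tau}}(-2\xi)|^2d\xi\le C\tau^{-1/2}\norm{q_{2\tau}}_2^2 .
\]
Together with Lemma \ref{lem:L2}, these two facts show that
\[
\norm{a_q(\cdot-i\tau\nu)}_{L^2(\Gamma_\tau)}=(c_n+o(1))\norm{q_{2\tau}}_2,\qquad c_n>0.
\]
Now \eqref{form2} follows from \eqref{type}. The last assertion follows from Lemma \ref{lem:cont}.
\end{proof}

\section{Uniqueness for almost every potential}

Let $D$ be a convex body. Let $\cD_\C$ be the Fr\'echet space of smooth complex functions on $\R^n$ supported in $D$. We write $\cD$ for either $\cD_\C$ or its subspace of real functions.

\begin{definition}\label{def:codim}
A set $\cN\subset\cD$ has \emph{infinite codimension} if the following holds for every integer $m\ge1$ and every dense real-linear subspace $H\subset\cD$. The set $\cN$ is covered by countably many closed sets $F$, and for each $F$ there is a real subspace $E\subset H$, with $m\le\dim E<\infty$, every translate of which meets $F$ in a set of Hausdorff dimension at most $\dim E-m$.
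\end{definition}

\begin{remark}
Such a set $F$ has no interior, so $\cN$ is meagre. If $\mu$ is a Gaussian measure with full support, its Cameron--Martin space $H$ is dense, and translations by elements of $H$ preserve null sets \cite{Bog}. By Fubini's theorem $\int_E\mu(F-h)\,dh=0$, so $\mu(F)=0$. Thus $\cN$ is $\mu$-null.
\end{remark}

\begin{theorem}\label{th:generic}
There is a set $\cN\subset\cD$ of infinite codimension with the following property. Let $q\in\cD\setminus\cN$, and let $p\in C_c^{n+1}(\R^n)$ be any complex potential. Suppose either that $p$ and $q$ have the same backscattering data, or that they have the same fixed angle data and $\supp p\subset D$. Then $p=q$.
\end{theorem}

We treat the two problems together, with $s=n+1$. Suppose that $p\neq q$ have the same data, and perturb $q$. To keep the data equal to first order, we must match $L_qh$ by some $L_ph'$. The next proposition says that this imposes infinitely many conditions on $h$. To prove it we place a tiny scatterer $h$ at the boundary of $D$, and show that the matching $h'$ would have to protrude from $D$.

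\begin{proposition}\label{prop:rank}
Let $p,q\in\cD_\C$ have norm at most $M$ in $X^s$, and suppose $p\ne q$. Then the map
\[
J:\cD_\C\to Y^s/\Ran L_p,\qquad Jh=[L_qh],
\]
has infinite rank.
\end{proposition}

\begin{proof}
Assume that $J$ has finite rank, and let $f=q-p$. We will show that $f=0$.

Let $x_0\in\partial D$ be a point with a unique supporting hyperplane, and let $\nu$ be the outer normal. A translation multiplies all our functions of $\xi$ by the same unimodular factor, so we may take $x_0=0$. The sets $\lambda D$ then lie in $\{\nu\cdot x\le0\}$, and their interiors increase to $\{\nu\cdot x<0\}$ as $\lambda\to\infty$. Choose $0\ne\chi\in C_c^\infty(\{\nu\cdot x<0\})$ and put
\[
h_\lambda(x)=\lambda^{n-s}\chi(\lambda x),\qquad \hat h_\lambda(\xi)=\lambda^{-s}\hat\chi(\xi/\lambda).
\]
For large $\lambda$ these functions belong to $\cD_\C$, and they are bounded in $X^s$.

\emph{Step 1: the mismatch.} Let
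\[
y_\lambda=L_qh_\lambda-L_ph_\lambda=(d\cB_q-d\cB_p)h_\lambda .
\]
This family is bounded in $Y^{s+1}$, and it is $O(\lambda^{-s})$ uniformly by \eqref{weak}. Hence $y_\lambda\to0$ in $Y^s$.

Fix $\xi$ with $e\cdot\xi\ne0$. Replacing $\xi$ by $\lambda\xi$ multiplies $k$ by $\lambda$, and does not change $\theta$ or $\omega$. By Lemma \ref{lem:optics} and the symmetry of the kernel of $R(k)$,
\[
\big(T_2(h_\lambda,f)+T_2(f,h_\lambda)\big)(\lambda\xi)
=\frac{i}{2\lambda k}\int e^{-i\lambda\xi\cdot x}h_\lambda(x)\big[If(x,-\theta)+If(x,\omega)+o(1)\big]dx,
\]
where $k=k(\xi)$ and the $o(1)$ is uniform on $D$. The support of $h_\lambda$ shrinks to $0$. So \eqref{second} gives
\begin{equation}\label{limit}
\lim_{\lambda\to\infty}\lambda^{s+1}y_\lambda(\lambda\xi)=\frac{\hat\chi(\xi)}{2ik}\big[If(0,-\theta)+If(0,\omega)\big].
\end{equation}

\emph{Step 2: the matching perturbation.} Choose a finite dimensional space $W\subset\cD_\C$ that $J$ maps isomorphically onto its range. Let $r_\lambda\in W$ satisfy $Jr_\lambda=Jh_\lambda$. Since $Jh_\lambda=[y_\lambda]\to0$, we have $r_\lambda\to0$ in $W$. The elements of $W$ are smooth, so $L_qr_\lambda\to0$ in $Y^{s+1}$.

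Now $y_\lambda-L_qr_\lambda$ lies in the closed range of $L_p$, and tends to zero in $Y^s$. By the open mapping theorem it equals $L_pv_\lambda$, for some $v_\lambda\to0$ in $X^s$. Therefore
\begin{equation}\label{match}
\hat v_\lambda-y_\lambda=-L_qr_\lambda-d\cB_pv_\lambda\longrightarrow0\quad\text{in }Y^{s+1}.
\end{equation}
It follows that $|\hat v_\lambda|\le C\jp\xi^{-s-1}$ on the closure of $U$. The same bound holds for $|\xi|\le\Lambda$, because $v_\lambda$ is bounded in $X^s$.

\emph{Step 3: blowing up.} The function $|\xi|^{2s}\lambda^{s+1}\hat v_\lambda(\lambda\xi)$ is the Fourier transform of a distribution supported in $\lambda D$, since $|\xi|^{2s}$ is a polynomial. It is bounded by $C|\xi|^{s-1}$. By \eqref{match}, it converges almost everywhere to $|\xi|^{2s}$ times the right side of \eqref{limit}, and hence also in the sense of tempered distributions. The limit is in $L^2$, and its inverse Fourier transform is supported in $\{\nu\cdot x\le0\}$.

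We claim that the same is true of
\[
G(\xi)=\frac{|\xi|^{2s}}{k(\xi)}\,\hat\chi(\xi)\,If\big(0,\omega(\xi)\big).
\]
For backscattering the two terms in \eqref{limit} are equal, so this is clear. For fixed angle data, $If(0,-e)$ is a constant and $|\xi|^{2s}/k(\xi)$ is a polynomial. So the first term contributes a combination of derivatives of $\chi$, which we may subtract.

By the Paley--Wiener theorem, for almost every $\xi'\perp\nu$ the function $t\mapsto G(\xi'+t\nu)$ belongs to the Hardy space $H^2$ of a half plane. It vanishes wherever $\omega\cdot\nu>0$, because the ray from $0$ in such a direction leaves $D$ at once. For \eqref{parB} this happens when $t>0$. For \eqref{parF},
\[
|\xi|^2\,\omega\cdot\nu=(e\cdot\nu)(|\xi'|^2-t^2)-2t\,e\cdot\xi' .
\]
For almost every $\xi'$ this is positive on an interval: near $t=0$ if $e\cdot\nu>0$, for large $t$ if $e\cdot\nu<0$, and on a half line if $e\cdot\nu=0$.

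A function in $H^2$ that vanishes on an interval is zero. Hence $G=0$. Since $\hat\chi\ne0$ almost everywhere, and the directions $\omega(\xi)$ are dense in the sphere, continuity gives $If(x_0,\omega)=0$ for all $\omega$.

The points with a unique supporting hyperplane are dense in $\partial D$, so this holds at every $x_0\in\partial D$. Every line that meets $D$ enters it at a boundary point. Thus $f$ integrates to zero over every line, and $f=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:generic}]
The union of two sets of infinite codimension has infinite codimension, so we may consider one set of data at a time.

Let $q\in\cD$ and let $p$ be as in the theorem. Then $\supp p\subset D$. For backscattering this follows from Theorem \ref{th:hull}. Hence $p\in X^{n+1}$, and $p\in\cD_\C$ by Corollary \ref{cor:smooth}. We may therefore take $\cN$ to be the projection to $\cD$ of
\[
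Z=\{(q,p)\in\cD\times\cD_\C:\ p\ne q,\ \text{$p$ and $q$ have the same data}\}.
\]
Fix $m$ and $H$ as in Definition \ref{def:codim}, and a pair $(q,p)\in Z$. Unmarked norms below are those of $X^s$ and $Y^s$. Let $M=\norm p+\norm q+1$, and take $\Lambda$, $\pi$ and $\kappa$ from Section \ref{sec:born}.

The map $J$ is continuous, and the complex span of $H$ is dense in $\cD_\C$. So $J(H)$ is infinite dimensional, by Proposition \ref{prop:rank}. Choose $E\subset H$ of real dimension $m+2\kappa$ on which $J$ is injective. For $h\in E$ and $h'\in X^s$ we then have $\norm h\le C\norm{L_qh-L_ph'}$. With \eqref{lin}, this gives
\begin{equation}\label{trans}
\norm h+\norm{h'}\le C\norm{L_qh-L_ph'}+C|\pi h'| .
\end{equation}

For $0<\epsilon<1$, let $F$ be the set of $q_1\in\cD$ with $\norm{q_1-q}\le\epsilon$ for which there is a $p_1\in X^s$ with
\[
\norm{p_1-p}\le\epsilon,\qquad \cA(p_1)=\cA(q_1).
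\]
This set is closed. Indeed, if $q_j\in F$ converge, pass to a subsequence along which $\pi p_j$ converges. Then $p_j$ is a Cauchy sequence by \eqref{proper}.

Suppose that $q_1,q_2\in F$ lie in the same translate of $E$. Put $h=q_1-q_2$ and $h'=p_1-p_2$. Since $\cA(q_1)-\cA(q_2)=\cA(p_1)-\cA(p_2)$ and $d\cA$ is Lipschitz,
\[
\norm{L_qh-L_ph'}\le C\epsilon\big(\norm h+\norm{h'}\big).
\]
If $\epsilon$ is small, \eqref{trans} gives $\norm{q_1-q_2}\le C|\pi p_1-\pi p_2|$. So each translate of $E$ meets $F$ in a Lipschitz image of a subset of $\C^\kappa$. Such a set has dimension at most $2\kappa=\dim E-m$.

We have shown that every point of $Z$ has a neighborhood in $Z$ whose projection lies in a set $F$ of the required kind. Since $Z$ is separable and metrizable, countably many of these neighborhoods cover it.
\end{proof}

\section{Examples}\label{sec:ex}

Proposition \ref{prop:abstract} tolerates any polynomial loss in the frequency. It therefore applies to perturbations of the highest order terms, for which the Born series need not converge.

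\begin{example}
Consider the acoustic equation $\Delta u+k^2(1+q)u=0$, where $q\in C^{n+2}_c(\R^n)$ is real and $1+q>0$. The total wave solves $u=e^{i\zeta\cdot x}+k^2R(k)(qu)$. This Fredholm equation is uniquely solvable for $k>0$ \cite[Ch.~8]{CK}, and for $\im k>0$ by self-adjointness. The far field is a known multiple of the integral in \eqref{LS}. As in Lemma \ref{lem:cont}, the backscattering data determine $a(\zeta)=\int e^{i\zeta\cdot x}qu\,dx$.

Here $u=e^{i\zeta\cdot x}+v$, where
\[
\big(-\Delta-z(1+q)\big)v=z\,e^{i\xi\cdot x}q_\tau .
\]
Pairing with $\bar v$ and taking imaginary parts gives $\norm v_2\le C|z|\tau^{-1/2}\norm{q_\tau}_2$ on $\Gamma_\tau$. Since $|z|\le(\tau+|\xi|)^2$, Proposition \ref{prop:abstract} applies with $N=2$. So backscattering determines the convex hull of $\supp q$, and vanishes only if $q=0$. Caustics and trapped rays are allowed.
\end{example}

\begin{example}
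Consider a dielectric in $\R^3$, governed by $\curl\curl E=k^2(1+q)E$, where $q\in C_c^\infty$ is real and $1+q>0$. Let $e_1,e_2,e_3$ be the standard basis and $b_j=\zeta\times e_j$. Then $b_j\cdot\zeta=0$ and $\sum_jb_j\cdot b_j=2z$. For $z\notin[0,\infty)$, let $E_j=b_je^{i\zeta\cdot x}+v_j$, where $v_j\in H(\curl)$ solves
\[
\big(\curl\curl-z(1+q)\big)v_j=z\,q\,b_je^{i\zeta\cdot x}.
\]
Put
\[
a(\zeta)=\frac1{2z}\sum_{j=1}^3\int e^{i\zeta\cdot x}\,q\;b_j\cdot E_j\,dx .
\]
This function is holomorphic. By limiting absorption, which follows from the integral equation in \cite[Ch.~9]{CK}, its boundary values at $\zeta=k\theta$, $k>0$, are combinations of backscattered far fields. So the argument of Lemma \ref{lem:cont} shows that those fields determine it.

As before, $\norm{v_j}_2\le C|z|\,|b_j|\,\tau^{-1/2}\norm{q_\tau}_2$ on $\Gamma_\tau$, and Proposition \ref{prop:abstract} applies with $N=2$. Thus no such body with $q\neq0$ is invisible to monostatic radar throughout an open set of frequencies and directions, and the echoes determine its convex hull.
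\end{example}

\begin{example}
Theorem \ref{th:hull} prevents a strong scatterer from imitating a weak one. Let $\cA$ be the backscattering map and $s=n+1$. For every $M$ there are $\epsilon>0$ and $C$ such that
\[
\norm{p-q}_{X^s}\le C\norm{\cA(p)-\cA(q)}_{Y^s}
\qquad\text{if }\norm q_{X^s}\le\epsilon,\ \ \norm p_{X^s}\le M .
\]
Otherwise there are $q_j\to0$ and $p_j$ that violate this with $C=j$. Then $\cA(p_j)\to0$. By \eqref{proper}, a subsequence of $p_j$ converges to some $p$ with $\cA(p)=0$. Corollary \ref{cor:smooth} and Theorem \ref{th:hull} give $p=0$. But $L_0$ is injective, because $\hat h$ is entire, and it has closed range. So the estimate holds in a neighborhood of zero, a contradiction.
\end{example}

\begin{example}[Non-Example]
The result for dielectrics fails if the permeability may also vary. Weston \cite{Weston} showed that a body with equal relative permittivity and permeability produces no backscattering along an axis of fourfold rotational symmetry. A spherically symmetric body of this kind has zero backscattering in every direction and at every frequency. The Born term sees only the difference of the two coefficients, so it cannot control multiple scattering as it does in Lemma \ref{lem:edge}.
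\end{example}

\section{Conclusions}

We have shown that multiple scattering cannot hide the edge of a scatterer from backscattering measurements. We have also shown that two different potentials can share backscattering or fixed angle data only through infinitely many coincidences. Neither argument needs any smallness, sign or symmetry.

We have not proved that the exceptional set $\cN$ is empty, so uniqueness for every pair of potentials remains open in both problems. For fixed angle data we do not have an analogue of Theorem \ref{th:hull}, and this is why part 2(b) confines the competitor to $D$. We also do not know whether Theorem \ref{th:hull} holds for all bounded potentials when $n\ge4$, or for all bounded indices of refraction.

\end{document}
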